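\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\tr}{tr}

\title{Faster Approximation Algorithms for Minimum Enclosing Convex Shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Minimum Enclosing Ball (MEB) problem asks for the smallest Euclidean ball that covers $n$ given points of $\R^d$. We give a randomized $(1+\epsilon)$-approximation algorithm with running time $\Ot(nd+\min(n,d)^{3/2}/\sqrt\epsilon)$. This improves the bounds $\Ot(nd+n\sqrt{d/\epsilon})$ of Allen-Zhu, Liao and Yuan and $\Ot(nd+nd^{2/3}\epsilon^{-1/3}+d/\epsilon)$ of Carmon, Jambulapati, Jin and Sidford. It is optimal up to logarithmic factors whenever $\epsilon\ge\min(n,d)/\max(n,d)^2$. The same method finds a Minimum Enclosing Convex Polytope (MECP) of fixed shape, and it approximates the maximum margin of a linear classifier to within $\epsilon$ in $\Ot(nd+d^{3/2}/\epsilon)$ time. The algorithm damps the motion of its iterates, on every time scale, against a sample of $\Ot(d)$ constraints. The damping makes it cheap to keep track of all the other constraints.
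\end{abstract}

\section{Introduction}

Let $x_1,\dots,x_n$ be points in $\R^d$. Their minimum enclosing ball (MEB) is the smallest Euclidean ball that covers them, and we write $R^*$ for its radius. Computing it is a basic task in geometry and a subroutine in machine learning \cite{TKC}. When $d$ is large one usually settles for a $(1+\epsilon)$-approximation, that is, an enclosing ball of radius at most $(1+\epsilon)R^*$.

Greedy coreset methods find such a ball in $O(nd/\epsilon)$ time \cite{Clarkson,Panigrahy}. Saha, Vishwanathan and Zhang \cite{SVZ} brought accelerated convex optimization to the problem. Their main result is a bound of $O(nd\mathcal Q/\sqrt\epsilon)$ for additive error $\epsilon$ in the squared radius, where $\mathcal Q\ge\max_i\|x_i\|$. Later progress came from randomization. Clarkson, Hazan and Woodruff \cite{CHW} obtained $\Ot(n/\epsilon^2+d/\epsilon)$ when the norms of the points are supplied. Allen-Zhu, Liao and Yuan \cite{ALY} obtained $\Ot(nd+n\sqrt{d/\epsilon})$, and Carmon, Jambulapati, Jin and Sidford \cite{CJJS} obtained $\Ot(nd+nd^{2/3}\epsilon^{-1/3}+d/\epsilon)$. These are the best first-order bounds that we know for dense inputs. In each of them, $n$ multiplies a power of $1/\epsilon$.

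We remove this product. Our algorithm runs in time
\[
\Ot\big(nd+\min(n,d)^{3/2}/\sqrt\epsilon\big).
\]
For $n\ge d$ the second term is smaller than that of \cite{ALY} by a factor $n/d$. Since $k^{3/2}/\sqrt\epsilon\le k^2+k/\epsilon$, the bound is also at most $\Ot(nd+d/\epsilon)$, which is the bound of \cite{CJJS} without its middle term. For example, when $n=d^{5/4}$ and $\epsilon=d^{-3/2}$ our time is nearly linear in the input size $d^{9/4}$, while both of those bounds give $d^{5/2}$. So does the bound $\Ot(nd+d^{5/2})$ that interior point methods achieve for linear programs \cite{BLL}. Interior point methods remain preferable for very small $\epsilon$.

The core of the algorithm is a solver for systems of linear inequalities over the unit ball. It also applies to the minimum enclosing convex polytope (MECP) problem and to the two learning problems considered in \cite{SVZ}, maximum margin classification and polytope distance.

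Several ingredients come from earlier work. Sketches that detect large changes on dyadic time scales are used in \cite{BLSS,CJJS}, and \cite{CJJS} hides the randomness of a sketch by rejection sampling. Our iteration combines the optimistic gradient step \cite{RS} with variance reduction \cite{JZ,Katyusha}. It also pulls the iterate toward averages from several time scales, much as the prox multi-point method \cite{KOSa} does. Our choice of constraints adapts the multiscale weights and iterated coverings of Jambulapati, Lee, Liu and Sidford \cite{JLLS}. For least squares, a comparable reduction from $n$ rows to $d$ rows is due to Agarwal et al.\ \cite{AKK}. The new step is to damp only the \emph{decrease} of each slack. Such damping cannot push the iterates away from a solution, and yet it bounds the total variation of all $n$ slacks, which pays for the sketches.

Section~\ref{sec:prelim} sets up notation and tools. Section~\ref{sec:meb} treats the MEB problem, Section~\ref{sec:mecp} the MECP problem, and Section~\ref{sec:ml} the learning applications. Section~\ref{sec:concl} discusses what remains open. The technical proofs are in Appendices~\ref{app:energy}--\ref{app:sampler}.

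\section{Definitions and Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm, $\|x\|_M^2=\ip{x}{Mx}$, $[n]=\{1,\dots,n\}$, $\mathrm{Id}$ for the identity matrix, and $\proj$ for the projection onto the unit ball. For real $v$ let
\[
v_+=\max(v,0),\qquad v_-=\max(-v,0),\qquad \psi(v)=\min(1,v^2).
\]
Time is counted on a real RAM with square roots, logarithms, and uniform and Gaussian random numbers. The notation $\Ot$ hides factors polylogarithmic in the dimensions and the inverse accuracy.

\begin{definition}
A \emph{system} consists of constraints $\ip{a_i}{w}\ge b_i$, $i\in[n]$, on $w\in\R^d$, where $\|a_i\|\le1$. It is \emph{$r$-feasible} if it has a solution of norm at most $r$. For $0<\delta\le 1/2$, a \emph{$\delta$-solution} is a vector $w$ with $\ip{a_i}{w}\ge b_i-\delta$ for all $i$.
\end{definition}

Put $L=\lceil C\log(2nd/\delta)\rceil$, where $C$ is a large absolute constant. In the proofs, constants hidden in $O(\cdot)$ do not depend on $C$, so $L$ may be assumed to exceed each of them. \emph{With high probability} (w.h.p.) means with failure probability at most $(ndL/\delta)^{O(1)}e^{-L}$.

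\begin{definition}
A \emph{Poisson sample} with intensities $(p_i)$ is a multiset in which the multiplicities of the indices $i$ are independent Poisson variables with means $p_i$. Sums over a multiset count multiplicity.
\end{definition}

We use three known results. The first is the matrix Bernstein inequality, applied to a Poisson sample as a limit of Bernoulli samples.

\begin{lemma}[\cite{Tropp}]\label{lem:bernstein}
Let $0\preceq Y_i\preceq\eta\,\mathrm{Id}$ be $k\times k$ matrices with $\sum_ip_iY_i\preceq \mathrm{Id}$, and let $S$ be a Poisson sample with intensities $(p_i)$. For $0<\tau\le1$, the operator norm of $\sum_{i\in S}Y_i-\sum_ip_iY_i$ exceeds $\tau$ with probability at most $2ke^{-\tau^2/(3\eta)}$.
\end{lemma}

The second is accelerated variance reduction for a quadratic. It follows from the case of equally smooth summands by splitting the rank one terms into at most $2q$ terms of trace at most $\kappa/q$.

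\begin{lemma}[\cite{Katyusha}]\label{lem:solver}
Let $M=\mathrm{Id}+\sum_{j=1}^qz_jz_j^\top$, where $z_j\in\R^d$ and $\sum_j\|z_j\|^2\le\kappa$. Given $g$ and $0<\tau<1/2$, one can compute in time $O(d(q+\sqrt{q\kappa})\log(1/\tau))$ a vector $y$ such that $\|y-M^{-1}g\|_M\le\tau\|M^{-1}g\|_M$ with probability at least $1-\tau$.
\end{lemma}

The third is the subsampled randomized Hadamard transform.

\begin{lemma}[\cite{BG}]\label{lem:srht}
For $n<d$ there is a random linear map $\Pi:\R^d\to\R^{d'}$ with $n\le d'=\Ot(n)$, which can be applied in $\Ot(d)$ time and has the following property. For any fixed subspace of dimension at most $n$, with probability at least $0.99$ all its vectors satisfy $\big|\|\Pi v\|^2-\|v\|^2\big|\le\|v\|^2/400$.
\end{lemma}

\subsection{Sampling Framework}

We can afford to read all $n$ constraints only $\Ot(1)$ times. We therefore need a way to find the constraints that have changed, and a way to choose a few constraints that stand in for the rest. The next two lemmas provide these.

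\begin{lemma}[Sampler]\label{lem:sampler}
Let $u_1,\dots,u_n\in\R^{d+1}$. After $\Ot(nd)$ preprocessing, one can maintain a set $U\subseteq[n]$ under insertions and deletions in $\Ot(d)$ time each, and answer the following query. Given $x\in\R^{d+1}$ and $\nu>0$, return a Poisson sample of $U$ with intensities $\nu\psi(\ip{u_i}{x})$, in time
\[
\Ot\Big(d+d\nu\sum_{i\in U}\psi(\ip{u_i}{x})\Big).
\]
Precisely, over $(ndL/\delta)^{O(1)}$ adaptively chosen operations, the answers can be coupled with fresh, exact Poisson samples so that w.h.p.\ they all agree and all the time bounds hold.
\end{lemma}
\begin{proof}
This is proved in Appendix~\ref{app:sampler}.
\end{proof}

From now on we treat these samples as exact. We also keep $U$ in an array, so that it can be sampled uniformly.

\begin{lemma}[One-sided sparsification]\label{lem:sparse}
Let $|U|=N\ge1$, let $1\le h\le e^{L/10}$, and put $m=\min(h,d)$. Let $u_i=(u_i',u_i'')\in\R^d\times\R$, $i\in U$, satisfy $\|u_i\|\le e^L$ and $\|u_i'\|^2\le h^2/(dN)$. Suppose that each $u_i$ can be computed in $O(d)$ time and that the queries of Lemma~\ref{lem:sampler} are available. Put $F(x)=\|x\|^2+\sum_{i\in U}\psi(\ip{u_i}{x})$. Then w.h.p.\ one can compute in $\Ot(hd)$ time a multiset $S$ of $O(mL^{15})$ elements of $U$ such that
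\begin{equation}\label{eq:sparse}
\sum_{i\in U}\psi(\ip{u_i}{x}_-)\le\frac Nm\sum_{i\in S}\ip{u_i}{x}_-^2+L^{-4}F(x)
\end{equation}
simultaneously for all $x$ with $e^{-L}\le F(x)\le e^L$.
\end{lemma}
\begin{proof}
This is proved in Appendix~\ref{app:sparse}.
\end{proof}

\section{Minimum Enclosing Ball}\label{sec:meb}

Our main result is the following.

\begin{theorem}\label{thm:meb}
Given $n$ points in $\R^d$ and $0<\epsilon<1$, one can compute in time
\[
\Ot\big(nd+\min(n,d)^{3/2}/\sqrt\epsilon\big)
\]
an enclosing ball whose radius is at most $(1+\epsilon)R^*$ with probability at least $0.99$.
\end{theorem}

We derive it from a statement about linear inequalities.

\begin{theorem}\label{thm:feas}
Given a $1$-feasible system, one can find with probability at least $0.8$
\begin{enumerate}
\item[(a)] a $\delta$-solution of norm at most $1$, in time $\Ot(nd+d^{3/2}/\delta)$;
\item[(b)] a $\delta$-solution of norm at most $1.01$, in time $\Ot(nd+\min(n,d)^{3/2}/\delta)$.
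\end{enumerate}
\end{theorem}

An answer can be checked in $O(nd)$ time, so $O(\log(1/p))$ repetitions reduce the failure probability to $p$. We stop every run at its time bound, so it is safe to call the algorithm on infeasible systems.

\subsection{Formulation as a Feasibility Problem}

Let $J(c)=\max_i\|x_i-c\|^2$ and let $c^*$ be its minimizer. As $J-\|\cdot\|^2$ is convex,
\begin{equation}\label{eq:growth}
J(c)\ge R^{*2}+\|c-c^*\|^2 .
\end{equation}
Thus an error of $r^2$ confines $c^*$ to a ball of radius $r$. Inside that ball, relative accuracy of order $r$ is enough to make progress.

\begin{proof}[Proof of Theorem~\ref{thm:meb} from Theorem~\ref{thm:feas}]
If the points do not all coincide, scale them so that $J(x_1)=1$. Then $1/2\le R^*\le1$. We maintain $c$ and $r\le1$ with $J(c)\le R^{*2}+r^2$, starting from $c=x_1$ and $r=1$.

Let $D=\|c^*-c\|$. By \eqref{eq:growth}, $D\le r$ and $J(c)-2r^2\le R^{*2}-D^2\le J(c)$. A grid of $O(1)$ pairs $(\varrho,\tau)$ with $0<\varrho\le r$ therefore contains one with
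\[
0\le\varrho-D\le r/100,\qquad 0\le\tau-(R^{*2}-D^2)\le r^2/100 .
\]
For each pair apply Theorem~\ref{thm:feas}(b) with
\[
a_i=\frac{x_i-c}{2},\qquad b_i=\frac{\|x_i-c\|^2-\tau}{4\varrho},\qquad\delta=\frac r{100}.
\]
Here $\|a_i\|\le1$ because $J(c)\le2$. Expanding the square gives
\[
J(c+\varrho w)=\tau+\varrho^2\|w\|^2+4\varrho\max_i(b_i-\ip{a_i}{w}).
\]
For the good pair, this identity shows that $(c^*-c)/\varrho$ solves the system, which is thus $1$-feasible. It also shows that the returned $w$ satisfies
\[
J(c+\varrho w)\le\tau+1.03\varrho^2+4\varrho\delta\le R^{*2}+r^2/10 .
\]
So we may replace $c$ by the best candidate and halve $r$. Once $r^2\le\epsilon/4$ we return the ball with center $c$ and radius $\sqrt{J(c)}\le(1+\epsilon)R^*$. There are $O(\log(2/\epsilon))$ calls, all with $\delta=\Omega(\sqrt\epsilon)$, and we repeat each often enough for a union bound.
\end{proof}

\subsection{The Algorithm}

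We turn to Theorem~\ref{thm:feas}(a). Fix a solution $w^*$ with $\|w^*\|\le1$. After discarding constraints with $b_i<-1$ and padding with zero coordinates, we may assume that $|b_i|\le1$ and that $d$ is a power of two. Set
\[
\alpha=L^{-11}d^{-1/2},\qquad\beta=\frac1{4L},
\]
and let $T$ be the least power of two with $T\ge L/(\alpha\delta)$. Then $T=\Ot(\sqrt d/\delta)$, and $n,d,T\le e^{L/10}$ if $C$ is large. The algorithm produces $w_0,\dots,w_{T-1}$ in the unit ball and returns their mean. The \emph{slack} of constraint $i$ at time $t$ is
\[
s_i(t)=\alpha\sum_{t'<t}(\ip{a_i}{w_{t'}}-b_i).
\]
A single slack can be evaluated in $O(d)$ time from the prefix sums of the iterates. The mean is a $\delta$-solution as soon as $s_i(T)\ge-L$ for all $i$.

\paragraph{Blocks.}
A \emph{block} is an interval of steps $I=[t_I,t_I+h_I)\subseteq[0,T)$, where $h_I$ is a power of two that divides $t_I$. It begins at time $t_I$ and ends at time $t_I+h_I$. There are fewer than $2T$ blocks, of fewer than $L$ different lengths. Every interval is the disjoint union of its maximal blocks, and there are at most $2L$ of these.

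Cut each block into \emph{epochs} of $m_I=\min(h_I,d)$ steps. Let $\bar w_I$ be the mean of $w_t$ over $I$. Let $\hat w_I$ be the mean over the preceding block of the same length, or $0$ if $t_I=0$. Write
\[
\Delta_{I,i}=s_i(t_I+h_I)-s_i(t_I)=\alpha h_I(\ip{a_i}{\bar w_I}-b_i).
\]

\paragraph{Levels.}
Each constraint has an integer \emph{level}, initially $0$, which records the rough size of its slack. Level $\ell$ has a mark $\mu_\ell$, a scale $\rho_\ell$ and a weight $\omega_\ell$:
\[
(\mu_\ell,\rho_\ell,\omega_\ell)=
\begin{cases}
(2^\ell-1,\ 2^\ell,\ 1/n)&\text{if }\ell\ge0,\\
(\ell,\ 1,\ 2^{-\ell}/n)&\text{if }\ell\le0.
\end{cases}
\]
To \emph{inspect} a constraint of level $\ell$, we compute its slack. We promote it to $\ell+1$ if the slack is at least $\mu_{\ell+1}$, and demote it to $\ell-1$ if the slack is at most $\mu_{\ell-1}$. A \emph{stay} is a maximal period that one constraint spends at one level $\ell$, and its weight is $\omega_\ell$. Let $Z(t)$ be the total weight of the stays begun at or before time $t$, so that $Z(0)=1$.

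No level exceeds $L$, because $s_i(t)\le T$. While $Z(t)\le L^2$, every level is at least $-\log_2(nL^2)\ge2-L$. For each $|\ell|\le L$ we keep the set $U_\ell$ of constraints of level $\ell$ in the structure of Lemma~\ref{lem:sampler}, built on the vectors $(a_i,b_i)$.

\paragraph{Samples.}
When a block $I$ begins, we apply Lemma~\ref{lem:sparse} to each nonempty $U_\ell$, with $h=h_I$ and
\begin{equation}\label{eq:u}
u_i=\frac{\alpha h_I\sqrt{\omega_\ell}}{\rho_\ell}\Big(a_i,\ \sqrt T\,(\ip{a_i}{\hat w_I}-b_i)\Big).
\end{equation}
This vector is linear in $(a_i,b_i)$, so the required queries are available. If $Z(t_I)\le L^2$, then $|U_\ell|\omega_\ell\le L^2$, and both norm conditions of the lemma follow. Let $S_I$ be the union of the resulting multisets.

Should $|S_I|$ exceed $m_IL^{17}$, we set $S_I=\emptyset$. Should $Z$ exceed $L^2$, we stop inspecting and use empty samples from then on. These two rules only serve to define the process in failed runs.

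\begin{figure}[t]
\hrule\medskip
\noindent\textbf{Algorithm 1: One-sided damping for linear inequalities.}

\smallskip
\noindent Set $z_0=0$. For $t=0,\dots,T-1$ do the following.
\begin{enumerate}
\item Compute $S_I$ for each block $I$ that begins at time $t$.
\item For each block $I$ with an epoch that begins at time $t$, set
\[
e_{I,i}\leftarrow s_i(t)-s_i(t_I)\quad(i\in S_I),\qquad
f_I\leftarrow\frac{\alpha L^2}{m_I}\sum_{i\in S_I}(e_{I,i})_-\,a_i .
\]
\item Set $w_t\leftarrow\proj\big(z_t+\sum_{I\ni t}f_I\big)$.
\item For each block $I\ni t$, draw $i$ uniformly from $S_I$ and set
\begin{gather*}
y_{I,i}\leftarrow\big(e_{I,i}+\alpha m_I(\ip{a_i}{w_t}-b_i)\big)_-,\\
\xi_I\leftarrow\frac{\alpha L^2|S_I|}{m_I}\big(y_{I,i}-(e_{I,i})_-\big)a_i,\qquad
\zeta_I\leftarrow\frac{\beta}{h_I}(\hat w_I-w_t).
\end{gather*}
If $S_I$ is empty, take $\xi_I=0$.
\item Set $z_{t+1}\leftarrow\proj\big(z_t+\sum_{I\ni t}(f_I+\xi_I+\zeta_I)\big)$.
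\item For each block $I$ that ends at time $t+1$ and each $\ell$, draw a Poisson sample of $U_\ell$ with intensities $L^4\psi(\Delta_{I,i}/\rho_\ell)$. Then inspect every sampled constraint once, at time $t+1$.
\end{enumerate}
Return $\frac1T\sum_tw_t$.
\medskip\hrule
\end{figure}

The full method is Algorithm~1. Its term $f_I+\xi_I$ pushes the iterate along $a_i$ when a sampled slack is about to fall below its value at the start of $I$. The term $\zeta_I$ keeps $\bar w_I$ near the prediction $\hat w_I$ that was used to choose the sample.

\subsection{Convergence and Running Time}

The first step is to show that the damping works on the sampled constraints. This does not depend on how they were chosen.

\begin{lemma}[Damping]\label{lem:energy}
We have $\E\,\mathcal E\le1$, where
\[
\mathcal E=\sum_I\Big(\frac{L^2}{2m_I}\sum_{i\in S_I}(\Delta_{I,i})_-^2+\frac\beta4\|\bar w_I-\hat w_I\|^2\Big).
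\]
\end{lemma}
\begin{proof}
This is proved in Appendix~\ref{app:energy}.
\end{proof}

The second step shows that downward motion controls all motion. With $\ell$ denoting the level of $i$ when $I$ begins, put
\[
V_I=\sum_{i=1}^n\omega_\ell\,\psi\big(\Delta_{I,i}/\rho_\ell\big),\qquad
V_I^-=\sum_{i=1}^n\omega_\ell\,\psi\big((\Delta_{I,i})_-/\rho_\ell\big).
\]
Let $V(t)$ and $V^-(t)$ be their sums over the blocks $I\subseteq[0,t)$. Call the inspections \emph{accurate} if every sample in line~6 contains all $i\in U_\ell$ with $|\Delta_{I,i}|\ge\rho_\ell/(40L)$. Such an index has intensity at least $L^2/1600\ge L$, so the inspections are accurate w.h.p.

\begin{lemma}[Variation of the slacks]\label{lem:levels}
Suppose that inspections have been carried out, accurately, up to time $t$. Then a constraint of level $\ell$ has $s_i(t)\ge\min(\ell,0)-2$, and
\[
Z(t)\le O(L)\,(1+V^-(t)),\qquad V(t)\le O(L^3)\,(1+V^-(t)).
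\]
\end{lemma}
\begin{proof}
This is proved in Appendix~\ref{app:levels}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:feas}(a)]
By Markov's inequality and a union bound, with probability at least $0.8$ we have $\mathcal E\le10$, the inspections are accurate, and all uses of Lemmas~\ref{lem:sampler} and~\ref{lem:sparse} succeed. Assume this. We show by induction that $Z(t)\le L^2$ for all $t$.

Suppose that this holds at all times before $t$, and let $I\subseteq[0,t)$. Then $|S_I|=O(m_IL^{16})$, so the sample was not discarded. For each level $\ell$ occupied at time $t_I$ take
\[
x=\omega_\ell^{-1/2}\big(\bar w_I-\hat w_I,\ T^{-1/2}\big).
\]
By \eqref{eq:u}, $\ip{u_i}{x}=\Delta_{I,i}/\rho_\ell$. Also $1/(L^2T)\le F(x)\le6n$, so \eqref{eq:sparse} applies, even though $x$ depends on the sample. Multiply \eqref{eq:sparse} by $\omega_\ell$, use $|U_\ell|\omega_\ell\le L^2$ and $\rho_\ell\ge1$, and sum over $\ell$:
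\[
V_I^-\le\frac{L^2}{m_I}\sum_{i\in S_I}(\Delta_{I,i})_-^2+\frac{V_I}{L^4}+\frac{2L+1}{L^4}\Big(\|\bar w_I-\hat w_I\|^2+\frac1T\Big).
\]
Summing over $I$, and using $\mathcal E\le10$ and then Lemma~\ref{lem:levels}, we get
\[
V^-(t)\le21+L^{-4}V(t)\le21+O(1/L)\,(1+V^-(t)).
\]
Hence $V^-(t)=O(1)$, $V(t)=O(L^3)$ and $Z(t)=O(L)\le L^2$. This completes the induction. All final levels are therefore at least $2-L$. Lemma~\ref{lem:levels} gives $s_i(T)\ge-L$, so the output is a $\delta$-solution.

It remains to count the work. Preprocessing takes $\Ot(nd)$ time. Line~1 costs $\Ot(h_Id)$ per block, line~2 costs $\Ot(m_Id)$ per epoch, and lines~3--5 cost $O(Ld)$ per step. Together this is $\Ot(Td)$.

Every weight is at least $1/n$, so there are at most $nZ(T)$ changes of level. Each costs $\Ot(d)$. The sum of the values $\psi(\Delta_{I,i}/\rho_\ell)$ in line~6 is at most $nV_I$ plus the number of level changes strictly inside $I$. Over all blocks this is at most $nV(T)+LnZ(T)=\Ot(n)$. By Lemma~\ref{lem:sampler}, line~6 costs $\Ot((T+n)d)$ in all. The total is $\Ot(nd+d^{3/2}/\delta)$.
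\end{proof}

\subsection{Fewer Points than Dimensions}

For $n<d$ we solve the system in a sketched space, and then correct the distortion by iterative refinement.

\begin{proof}[Proof of Theorem~\ref{thm:feas}(b)]
For $n\ge d$ use part (a). Otherwise let $X$ be the span of the $a_i$, apply Lemma~\ref{lem:srht} to it, and compute all $\Pi a_i$. Define a symmetric operator $G$ on $X$ by $\ip{v}{Gv'}=\ip{\Pi v}{\Pi v'}$. Its eigenvalues lie in $[1-\eta,1+\eta]$, where $\eta=1/400$.

Suppose that the system $(a_i,b_i)$ is $r$-feasible with $r\le1$. Its solution $w^*$ can be taken in $X$. The system $(\Pi a_i,b_i)$ then has the solution $\Pi G^{-1}w^*$, of norm at most $r/\sqrt{1-\eta}$. After rescaling, part (a) finds a $\delta'$-solution with the same norm bound in time $\Ot(n^2+n^{3/2}/\delta')$.

Every iterate of Algorithm~1 is a linear combination of the constraint vectors. Since $d'\ge n$, carrying the $n$ coefficients along changes the cost only by a constant factor. So the answer has the form $\Pi v$ for a vector $v\in X$ that we can compute in $O(nd)$ time. It satisfies
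\[
\|v\|\le\frac r{1-\eta},\qquad\ip{a_i}{Gv}\ge b_i-\delta',\qquad\|Gv-v\|\le2\eta r .
\]
Hence the system $(a_i,\ b_i-\delta'-\ip{a_i}{v})$ is $2\eta r$-feasible.

Start from $r=1$ and repeat this $k$ times, where $k$ is the least integer with $(2\eta)^k\le\delta/2$, and $\delta'=\delta/(2k)$. The final right-hand sides are at most $(2\eta)^k$. Thus the sum of the $k$ vectors $v$ is a $\delta$-solution. Its norm is at most $1/((1-\eta)(1-2\eta))<1.01$. Repeating each inner call $O(\log(2k))$ times gives the stated probability.
\end{proof}

\subsection{Additive Error and Optimality}\label{sec:opt}

If all $\|x_i\|\le\mathcal Q$, then $R^*\le\mathcal Q$. So Theorem~\ref{thm:meb} gives the guarantee of \cite{SVZ}, a squared radius of at most $R^{*2}+\epsilon$, in time $\Ot(nd+\min(n,d)^{3/2}\mathcal Q/\sqrt\epsilon)$.

For $n\ge2$, an algorithm that is given only the coordinates must read $\Omega(nd)$ of them. Indeed, any multiplicative approximation distinguishes the all-zero input from an input with one nonzero coordinate. Theorem~\ref{thm:meb} is therefore optimal up to logarithmic factors when $\epsilon\ge\min(n,d)/\max(n,d)^2$.

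For smaller $\epsilon$ we have no unconditional lower bound to match. However, the second term is tied to the cost of solving dense linear systems.

\begin{lemma}\label{lem:linear}
Let $A\in\R^{d\times d}$ have unit rows and least singular value at least $\sigma$. Then $Ay=b$ can be solved to relative error $\tau$ in $O(\log(2d/(\sigma\tau)))$ rounds. Each round takes $O(d^2)$ time plus one $(1+\epsilon)$-approximate MEB computation on $2d$ points in $\R^d$, with $\epsilon=\sigma^2/(16d)$.
\end{lemma}
\begin{proof}
Put $r=\sqrt\epsilon$ and scale $b$ so that $\|b\|=\sigma r$. Then $\sigma r/\sqrt d\le\|y\|\le r$. Let $a_i$ be the rows of $A$, and take the points $(b_i\pm1)a_i$. Their squared distances from $c$ are
\[
1\pm2(b_i-\ip{a_i}{c})+\|c-b_ia_i\|^2 .
\]
At $c=y$ these are at most $1+r^2$. The returned center thus has $J(c)\le(1+r^2)^3\le1+4r^2$. It follows that $\|Ac-b\|_\infty\le2r^2$, and so $\|c-y\|\le2r^2\sqrt d/\sigma=r/2$. Replace $b$ by $2(b-Ac)$ and repeat.
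\end{proof}

With Theorem~\ref{thm:meb} this gives time $\Ot(d^2/\sigma)$, the same as the accelerated Kaczmarz method \cite{LS}. Lowering either exponent in $d^{3/2}/\sqrt\epsilon$ would improve on that bound.

\section{Minimum Enclosing Convex Polytope}\label{sec:mecp}

Fix a shape $\{x:\ip{v_i}{x}\le1,\ i\in[m]\}$ with $m$ faces and $\|v_i\|\le\mathcal W$. The MECP problem asks for the least magnification of this shape that covers $x_1,\dots,x_n$ after a translation $c$. Following \cite{SVZ} we require $\|c\|\le\mathcal Q$. The bound stated there for additive error $\epsilon$ is $O(mnd\mathcal Q\mathcal W/\epsilon)$.

\subsection{Formulation as a Feasibility Problem}

Compute $g_i=\max_j\ip{v_i}{x_j}$ for all $i$, once, in $O(mnd)$ time. The optimal magnification is
\[
\min_{\|c\|\le\mathcal Q}\ \max_i\ (g_i-\ip{v_i}{c}),
\]
and it lies between $\max_ig_i-\mathcal Q\mathcal W$ and $\max_ig_i$. It is at most $\tau$ exactly when the system with $a_i=v_i/\mathcal W$ and $b_i=(g_i-\tau)/(\mathcal Q\mathcal W)$ is $1$-feasible.

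For $\epsilon\le\mathcal Q\mathcal W$, bisect on $\tau$ down to an interval of length $\epsilon/2$, using Theorem~\ref{thm:feas}(a) with $\delta=\epsilon/(2\mathcal Q\mathcal W)$. A verified $\delta$-solution gives magnification at most $\tau+\epsilon/2$. Repeated failure shows, with the desired confidence, that the optimum exceeds $\tau$. We obtain additive error $\epsilon$ in time
\[
\Ot\big(mnd+d^{3/2}\mathcal Q\mathcal W/\epsilon\big).
\]

\section{Applications to Machine Learning}\label{sec:ml}

\subsection{Finding Large Margin Classifiers}

Given points $x_i$ in the unit ball and labels $y_i\in\{\pm1\}$, the maximum margin is $\max_{\|w\|\le1}\min_iy_i\ip{x_i}{w}$. The same bisection, with $a_i=y_ix_i$ and $b_i=\tau$, finds a classifier whose margin is within $\epsilon$ of the maximum in time $\Ot(nd+d^{3/2}/\epsilon)$.

For dense data with $n\ge d$, the earlier bounds are $\Ot(nd+n\sqrt d/\epsilon)$ \cite{CJST}, $\Ot(nd+n(d/\epsilon)^{2/3}+d/\epsilon^2)$ \cite{CJJS} and $\Ot(nd\,\epsilon^{-2/3}+\epsilon^{-2})$ \cite{KOSb}. Ours is at most each of them. For the last one, note that $d^{3/2}/\epsilon=(d^2\epsilon^{-2/3})^{3/4}(\epsilon^{-2})^{1/4}$. The algorithms of \cite{CJST,KOSb} also exploit sparsity, which ours does not.

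\subsection{Computing Polytope Distance}

By the minimax theorem, the distance from the origin to the convex hull of $x_1,\dots,x_n$ equals $\max_{\|w\|\le1}\min_i\ip{x_i}{w}$. For points in the unit ball we thus obtain this distance to within $\epsilon$ in time $\Ot(nd+d^{3/2}/\epsilon)$. The output is a direction that certifies the lower estimate. It does not include a nearest point of the hull.

\section{Conclusions and Future Work}\label{sec:concl}

After nearly linear preprocessing, an approximate MEB costs $\Ot(nd+\min(n,d)^{3/2}/\sqrt\epsilon)$ time, so the price of accuracy depends only on the smaller dimension of the input. The bound is nearly linear, and hence essentially optimal, for $\epsilon\ge\min(n,d)/\max(n,d)^2$.

We have not settled whether nearly linear time is possible for every inverse polynomial $\epsilon$. By Lemma~\ref{lem:linear}, a positive answer would solve all polynomially conditioned dense $d\times d$ linear systems in $\Ot(d^2)$ time. It is also open whether $nd$ can be replaced by the number of nonzero coordinates in our bound. Finally, we made no attempt to reduce the powers of $L$, and they are too large for the algorithm to be practical as written.

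\begin{thebibliography}{99}

\bibitem{AKK} N.~Agarwal, S.~Kakade, R.~Kidambi, Y.~T. Lee, P.~Netrapalli, and A.~Sidford. Leverage score sampling for faster accelerated regression and ERM. In \emph{ALT}, 2020. arXiv:1711.08426.

\bibitem{Katyusha} Z.~Allen-Zhu. Katyusha: The first direct acceleration of stochastic gradient methods. In \emph{STOC}, 2017.

\bibitem{ALY} Z.~Allen-Zhu, Z.~Liao, and Y.~Yuan. Optimization algorithms for faster computational geometry. In \emph{ICALP}, 2016.

\bibitem{BG} C.~Boutsidis and A.~Gittens. Improved matrix algorithms via the subsampled randomized Hadamard transform. \emph{SIAM J. Matrix Anal. Appl.}, 34(3), 2013.

\bibitem{BLL} J.~van den Brand, Y.~T. Lee, Y.~P. Liu, T.~Saranurak, A.~Sidford, Z.~Song, and D.~Wang. Minimum cost flows, MDPs, and $\ell_1$-regression in nearly linear time for dense instances. In \emph{STOC}, 2021.

\bibitem{BLSS} J.~van den Brand, Y.~T. Lee, A.~Sidford, and Z.~Song. Solving tall dense linear programs in nearly linear time. In \emph{STOC}, 2020. arXiv:2002.02304.

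\bibitem{CJJS} Y.~Carmon, A.~Jambulapati, Y.~Jin, and A.~Sidford. A whole new ball game: A primal accelerated method for matrix games and minimizing the maximum of smooth functions. In \emph{SODA}, 2024. arXiv:2311.10886.

\bibitem{CJST} Y.~Carmon, Y.~Jin, A.~Sidford, and K.~Tian. Variance reduction for matrix games. In \emph{NeurIPS}, 2019.

\bibitem{Clarkson} K.~L. Clarkson. Coresets, sparse greedy approximation, and the Frank--Wolfe algorithm. In \emph{SODA}, 2008.

\bibitem{CHW} K.~L. Clarkson, E.~Hazan, and D.~P. Woodruff. Sublinear optimization for machine learning. \emph{J. ACM}, 59(5), 2012. arXiv:1010.4408.

\bibitem{JLLS} A.~Jambulapati, J.~R. Lee, Y.~P. Liu, and A.~Sidford. Sparsifying generalized linear models. In \emph{STOC}, 2024. arXiv:2311.18145.

\bibitem{JZ} R.~Johnson and T.~Zhang. Accelerating stochastic gradient descent using predictive variance reduction. In \emph{NIPS}, 2013.

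\bibitem{KOSa} I.~Karmarkar, L.~O'Carroll, and A.~Sidford. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347, 2026.

\bibitem{KOSb} I.~Karmarkar, L.~O'Carroll, and A.~Sidford. Fast, parallel, query-efficient binary classification. arXiv:2607.04062, 2026.

\bibitem{LS} Y.~T. Lee and A.~Sidford. Efficient accelerated coordinate descent methods and faster algorithms for solving linear systems. In \emph{FOCS}, 2013.

\bibitem{Panigrahy} R.~Panigrahy. Minimum enclosing polytope in high dimensions. arXiv:cs/0407020, 2004.

\bibitem{RS} A.~Rakhlin and K.~Sridharan. Optimization, learning, and games with predictable sequences. In \emph{NIPS}, 2013.

\bibitem{SVZ} A.~Saha, S.~V.~N. Vishwanathan, and X.~Zhang. New approximation algorithms for minimum enclosing convex shapes. In \emph{SODA}, 2011. arXiv:0909.1062.

\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12(4), 2012.

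\bibitem{TKC} I.~W. Tsang, J.~T. Kwok, and P.-M. Cheung. Core vector machines: Fast SVM training on very large data sets. \emph{J. Mach. Learn. Res.}, 6:363--392, 2005.

\end{thebibliography}

\appendix
\section*{Appendix}

\section{Proof of Lemma~\ref{lem:energy}}\label{app:energy}

We start with the standard inequality for an optimistic step. At step $t$ put $f=\sum_{I\ni t}f_I$ and $g=\sum_{I\ni t}(\xi_I+\zeta_I)$. The optimality conditions of the two projections give
\begin{align*}
2\ip{f+g}{w^*-z_{t+1}}&\le\|z_t-w^*\|^2-\|z_{t+1}-w^*\|^2-\|z_{t+1}-z_t\|^2,\\
2\ip{f}{z_{t+1}-w_t}&\le\|z_{t+1}-z_t\|^2-\|z_{t+1}-w_t\|^2 .
\end{align*}
Adding these to $2\ip{g}{z_{t+1}-w_t}\le\|g\|^2+\|z_{t+1}-w_t\|^2$ yields
\[
2\ip{f+g}{w^*-w_t}\le\|z_t-w^*\|^2-\|z_{t+1}-w^*\|^2+\|g\|^2 .
\]
Since $g$ is a sum of at most $2L$ vectors, summing over $t$ gives
\begin{equation}\label{eq:regret}
\sum_I\sum_{t\in I}(A_{I,t}+B_{I,t})\le\frac12,
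\end{equation}
where, with all quantities taken at step $t$,
\[
A_{I,t}=\ip{f_I+\xi_I}{w^*-w_t}-L\|\xi_I\|^2,\qquad B_{I,t}=\ip{\zeta_I}{w^*-w_t}-L\|\zeta_I\|^2 .
\]

We first bound $A_{I,t}$. Fix $I$ and write $m=m_I$, $e_i=e_{I,i}$ and $r_{i,t}=s_i(t+1)-s_i(t)$. For every $i\in S_I$ put $y_i=(e_i+mr_{i,t})_-$. The function $\phi(v)=\frac12v_-^2$ is convex and has the $1$-Lipschitz derivative $-v_-$. Therefore
\[
\phi(e_i)\ge\phi(e_i+mr_{i,t})+my_ir_{i,t}+\tfrac12\big(y_i-(e_i)_-\big)^2 .
\]
Feasibility of $w^*$ gives $\alpha\ip{a_i}{w^*-w_t}\ge-r_{i,t}$, and $y_i\ge0$. Let $\E_t$ be the expectation over the draws in line~4, which are made after $w_t$ is fixed. Then
\begin{align*}
\E_t\ip{f_I+\xi_I}{w^*-w_t}&\ge-\frac{L^2}m\sum_{i\in S_I}y_ir_{i,t}\\
&\ge\frac{L^2}{m^2}\sum_{i\in S_I}\Big(\phi(e_i+mr_{i,t})-\phi(e_i)+\tfrac12\big(y_i-(e_i)_-\big)^2\Big),\\
L\,\E_t\|\xi_I\|^2&\le\alpha^2L^3|S_I|\cdot\frac{L^2}{m^2}\sum_{i\in S_I}\big(y_i-(e_i)_-\big)^2 .
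\end{align*}
As $|S_I|\le dL^{17}$, we have $\alpha^2L^3|S_I|\le1/2$. Hence
\[
\E_tA_{I,t}\ge\frac{L^2}{m^2}\sum_{i\in S_I}\big(\phi(e_i+mr_{i,t})-\phi(e_i)\big).
\]
Over the $m$ steps of an epoch, Jensen's inequality gives $\frac1m\sum_t\phi(e_i+mr_{i,t})\ge\phi(e_i+\sum_tr_{i,t})$. The last argument is the value of $e_i$ for the next epoch, or $\Delta_{I,i}$ after the last epoch. In the first epoch $e_i=0$. So the sum over epochs telescopes:
\begin{equation}\label{eq:A}
\sum_{t\in I}\E_tA_{I,t}\ge\frac{L^2}{2m_I}\sum_{i\in S_I}(\Delta_{I,i})_-^2 .
\end{equation}

Next, $L\|\zeta_I\|^2\le\frac\beta{4h_I}\|\hat w_I-w_t\|^2$ by the choice of $\beta$. Expanding the inner product gives
\[
B_{I,t}\ge\frac\beta{2h_I}\Big(\tfrac12\|w_t-\hat w_I\|^2+\|w_t-w^*\|^2-\|\hat w_I-w^*\|^2\Big),
\]
and by Jensen's inequality
\begin{equation}\label{eq:B}
\sum_{t\in I}B_{I,t}\ge\frac\beta4\|\bar w_I-\hat w_I\|^2+\frac\beta2\big(\|\bar w_I-w^*\|^2-\|\hat w_I-w^*\|^2\big).
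\end{equation}
Over the blocks of one length, the last term telescopes to at least $-\beta/2$. Take expectations in \eqref{eq:regret} and insert \eqref{eq:A} and \eqref{eq:B}. This gives $\E\,\mathcal E\le1/2+\beta L/2\le1$. \qed

\section{Proof of Lemma~\ref{lem:levels}}\label{app:levels}

Fix a constraint $i$, and let $V_i^-$ be its contribution to $V^-(t)$. We treat time $0$ as an inspection. Note that $\mu_{\ell+1}-\mu_\ell=\rho_\ell$ and $\rho_\ell/2\le\mu_\ell-\mu_{\ell-1}\le\rho_\ell$.

\paragraph{The level follows the slack.}
Suppose that $i$ has level $\ell$ after an inspection at time $t_0$, and is not inspected strictly between $t_0$ and $t_1$. By accuracy, its slack changes by less than $\rho_\ell/(40L)$ on each of the at most $2L$ maximal blocks of $[t_0,t_1-1)$. One more step changes it by at most $2\alpha\le1/20$. Thus $|s_i(t_1)-s_i(t_0)|\le\rho_\ell/10$.

By induction over inspections, the slack lies strictly between $\mu_{\ell-1}$ and $\mu_{\ell+1}$ after each inspection that leaves $i$ at level $\ell$, and each stay at level $\ell$ starts within $\rho_\ell/5$ of $\mu_\ell$. Throughout the stay, including its end,
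\begin{equation}\label{eq:window}
\mu_{\ell-1}-\rho_\ell/10\le s_i\le\mu_{\ell+1}+\rho_\ell/10 .
\end{equation}
This proves the first claim.

\paragraph{The weight of the stays.}
Consider a stay $P$ at level $\ell$, cut off at time $t$. For blocks $I\subseteq P$ put $v_I=\Delta_{I,i}/\rho_\ell$, and let $D_P=\sum_{I\subseteq P}(v_I)_-^2$. By \eqref{eq:window}, $|v_I|\le2.2$. Writing $\omega_P$ for the weight of $P$, we therefore have
\begin{equation}\label{eq:DP}
\sum_P\omega_PD_P\le5V_i^- .
\end{equation}
If $P$ ends in a demotion, the slack falls by at least $(1/2-1/5)\rho_\ell$ over $P$. The Cauchy--Schwarz inequality over the maximal blocks of $P$ then gives $D_P\ge0.09/(2L)$. So these stays have total weight $O(L)V_i^-$.

The number of promotions from $\ell$ to $\ell+1$ is at most the number of demotions from $\ell+1$ to $\ell$, plus one if $0\le\ell<L$. The last stay either has weight $1/n$, or has a level $\ell<0$ that was reached at some point by a demotion from $\ell+1$. Since $\omega_\ell\le2\omega_{\ell+1}$, we conclude that
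\begin{equation}\label{eq:stays}
\sum_P\omega_P\le O(L)\,(V_i^-+1/n).
\end{equation}
Summing over $i$ bounds $Z(t)$.

\paragraph{Upward motion.}
If $v=v'+v''$, then
\[
\sqrt{(v'_+)^2+(v''_+)^2}\le v_++\sqrt{(v'_-)^2+(v''_-)^2},
\]
as one checks for each pattern of signs. Fix a maximal block of $P$. Let $X_j$ and $Y_j$ be the Euclidean norms of the positive and negative parts of $(v_I)$, where $I$ runs over the sub-blocks obtained by $j$ halvings. The last inequality and the triangle inequality give $X_{j+1}\le X_j+Y_{j+1}$. Since $X_0\le2.2$, we get $X_j^2\le10+2L\sum_kY_k^2$.

Sum over $j$ and over the maximal blocks of $P$ to obtain $\sum_{I\subseteq P}v_I^2\le O(L^2)(1+D_P)$. At most $L$ further blocks begin in $P$ and end after it, and each contributes at most $\omega_P$ to $V(t)$. The contribution of $i$ to $V(t)$ is thus at most $O(L^2)\sum_P\omega_P(1+D_P)$. Now apply \eqref{eq:DP} and \eqref{eq:stays}, and sum over $i$. \qed

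\section{Proof of Lemma~\ref{lem:sparse}}\label{app:sparse}

We construct a shrinking sequence of ellipsoids, use them to partition the sublevel sets of $F$, and take a union bound over the cells. The use of one ellipsoid per scale follows \cite{JLLS}. We give a full proof because we need a bounded, one-sided loss and a running time independent of $N$.

Put $\kappa=h^2/d$ and $\pi=mL^{13}$. Note that $\min(d,\kappa)\le m$ and $\sqrt{m\kappa}\le h$. Sums over $i$ run over $U$ unless stated otherwise.

\subsection{The Ellipsoids}

We construct matrices $M_0\preceq M_1\preceq\dots\preceq M_K$, starting from $M_0=(m/N)\mathrm{Id}$. For the analysis define
\[
\sigma_{k,i}=\|u_i\|_{M_k^{-1}},\qquad\lambda_k=\sum_i\psi(\sigma_{k,i}),\qquad H_k=\mathrm{Id}+\sum_i\frac{u_iu_i^\top}{1+\sigma_{k,i}^2},
\]
together with $\lambda_{-1}=N$ and $H_{-1}=\mathrm{Id}$. The sequence $\lambda_k$ is nonincreasing.

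In round $k$, draw $q=\Theta(L)$ vectors $g_j$, each within $M_k$-distance $1/100$ of an independent centered Gaussian vector with covariance $M_k^{-1}$. Define
\[
\hat\sigma_i^2=\frac1q\sum_j\ip{u_i}{g_j}^2,\qquad\hat\psi_i=\frac1q\sum_j\psi(\ip{u_i}{g_j}).
\]
These are evaluated only for sampled indices. Each $\ip{u_i}{g_j}$ is within $\sigma_{k,i}/100$ of a Gaussian with variance $\sigma_{k,i}^2$. By scalar concentration, w.h.p.\ every $i$ has $\sigma_{k,i}^2/2\le\hat\sigma_i^2\le2\sigma_{k,i}^2$, and has $|\ip{u_i}{g_j}|\ge\sigma_{k,i}/2$ for at least half of the $j$. Hence
\[
\psi(\sigma_{k,i})/8\le\hat\psi_i\le2\psi(\sigma_{k,i}).
\]

The union of $q$ answers of the sampler is a Poisson sample with intensities $\nu\hat\psi_i$, for any $\nu$ we choose. Double $\nu$, starting from $1/N$, until such a sample has at least $100L$ elements. W.h.p.\ this happens at $\nu=\Theta(L/\lambda_k)$. If $\nu$ exceeds $e^{6L}$ first, we stop with $K=k$, and w.h.p.\ $\lambda_K\le e^{-5L}$. Otherwise $\lambda_k=\Omega(e^{-6L})$, and we obtain an estimate $\hat\lambda$ with $\Omega(\lambda_k)\le\hat\lambda\le\lambda_k$. In that case put
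\[
p_{k,i}=\pi\Big(\frac1N+\frac{8\hat\psi_i}{\hat\lambda}\Big),\qquad\text{so that}\qquad p_{k,i}\ge\frac{\pi\psi(\sigma_{k,i})}{\lambda_k},\quad\sum_ip_{k,i}=O(\pi).
\]
Draw a Poisson sample $S_k$ with these intensities and set
\[
M_{k+1}=M_k+\frac{32m}{\hat\lambda}\Big(\mathrm{Id}+\sum_{i\in S_k}\frac{u_iu_i^\top}{p_{k,i}(1+\hat\sigma_i^2)}\Big).
\]

Let $\bar M$ be the mean of $M_{k+1}$ over the draw of $S_k$. It lies between $M_k+(16m/\lambda_k)H_k$ and $M_k+O(m/\lambda_k)H_k$. Each random summand of $M_{k+1}$ is at most $O(m/\pi)M_k\preceq O(L^{-13})\bar M$. After conjugation by $\bar M^{-1/2}$, Lemma~\ref{lem:bernstein} shows that w.h.p.\ $M_{k+1}$ lies between $(1-L^{-3})\bar M$ and $(1+L^{-3})\bar M$. Thus, during the first $L^3$ rounds,
\begin{equation}\label{eq:M}
M_{k+1}\succeq\frac{8m}{\lambda_k}H_k,\qquad M_k\preceq O(m)\sum_{j=-1}^{k-1}\frac{H_j}{\lambda_j}.
\end{equation}

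\paragraph{Number of rounds.}
The leading $d\times d$ submatrix of $H_k-\mathrm{Id}$ has trace at most $\kappa$. By interlacing, the eigenvalues of $H_k-\mathrm{Id}$ other than the largest sum to at most $\kappa$. So $\tr(H_k^{-1}(H_k-\mathrm{Id}))\le1+\min(d,\kappa)\le2m$. Let $\Phi_k=\sum_i\log(1+\sigma_{k,i}^2)$. Concavity of the logarithm and \eqref{eq:M} give
\[
\Phi_{k+1}-\Phi_k\le\sum_i\frac{\sigma_{k+1,i}^2-\sigma_{k,i}^2}{1+\sigma_{k,i}^2}\le\tr\big(M_{k+1}^{-1}(H_k-\mathrm{Id})\big)-\frac{\lambda_k}2\le-\frac{\lambda_k}4 .
\]
Since $\sigma_{k,i}^2\le Ne^{2L}$, we have $\lambda_k/2\le\Phi_k\le O(L)\lambda_k$. Hence $\Phi_k$ shrinks by a factor $1-\Omega(1/L)$ in each round. It starts at $O(LN)$ and is $\Omega(e^{-6L})$ for $k<K$, so $K=O(L^2)$.

\paragraph{Cost of a round.}
All sampling takes $\Ot(md)$ time, and w.h.p.\ $|S_k|=O(\pi)$. It remains to produce the vectors $g_j$. We store $M_k$ in the form $c_k(\mathrm{Id}+\sum_jz_jz_j^\top)$, with $\Ot(m)$ vectors $z_j=(z_j',z_j'')$. Because $p_{k,i}\ge\pi/N$, each sampled term has $\|u_i'\|^2/p_{k,i}\le\kappa/\pi$. It follows that $\sum_j\|z_j'\|^2=O(\kappa)$, and in the same way $\sum_j\|z_j\|^2\le e^{O(L)}$.

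By Lemma~\ref{lem:solver}, a system in the leading $d\times d$ submatrix can be solved w.h.p.\ to accuracy $e^{-O(L)}$ in time $\Ot(d(m+\sqrt{m\kappa}))=\Ot(hd)$. Block elimination reduces a system in $M_k$ to two such systems. It amplifies errors by at most $e^{O(L)}$, since that bounds the condition number of $M_k$. The stored form gives a Gaussian vector with covariance $M_k$ in $\Ot(md)$ time. Applying the approximate inverse to it gives $g_j$.

\subsection{The Partitions}

We need a covering bound, which is the usual perceptron argument.

\begin{lemma}\label{lem:cover}
Let $M\succ0$. A set with squared $M$-diameter at most $D$ can be split into at most $(2N+1)^{4D}$ cells, on each of which every $\ip{u_i}{x}$ varies by at most $\sigma_i=\|u_i\|_{M^{-1}}$.
\end{lemma}
\begin{proof}
Fix a point $x_0$ of the set. Given $x$ in the set, start from $y=x_0$. While some $i$ has $|\ip{u_i}{x-y}|>\sigma_i/2$, add $\pm M^{-1}u_i/(2\sigma_i)$ to $y$, with the sign of $\ip{u_i}{x-y}$. Each move reduces $\|x-y\|_M^2$ by more than $1/4$, so there are at most $4D$ moves. Group the points $x$ by their sequences of moves.
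\end{proof}

Let $\chi\in[e^{-L},2e^L]$ be a power of two, and let $\mathcal K=\{x:F(x)\le\chi\}$. Note that $0\in\mathcal K$. Starting from $\mathcal P_{-1}=\{\mathcal K\}$, obtain $\mathcal P_k$ by applying Lemma~\ref{lem:cover} with $M_k$ to each cell of $\mathcal P_{k-1}$.

Let $y$ be the difference of two points in one cell of $\mathcal P_{k-1}$. Since $\psi(v-v')\le2\psi(v)+2\psi(v')$, we have $F(y)\le4\chi$. For $0\le j<k$ we have $|\ip{u_i}{y}|\le\sigma_{j,i}$, and so
\[
\frac{\ip{u_i}{y}^2}{1+\sigma_{j,i}^2}\le\psi(\ip{u_i}{y}).
\]
Thus $\|y\|_{H_j}^2\le F(y)\le4\chi$ for $-1\le j<k$. By \eqref{eq:M}, the cell has squared $M_k$-diameter $O(L^2)m\chi/\lambda_{k-1}$. There are $O(L^2)$ refinements and $\log(2N+1)\le L$. Therefore
\begin{equation}\label{eq:entropy}
\log|\mathcal P_k|\le O(L^5)\,m\chi/\lambda_{k-1}\qquad(0\le k\le K).
\end{equation}

\subsection{The Sample}

The output $S$ is a fresh Poisson sample with intensities $p_i=\pi/N+\sum_{k<K}p_{k,i}$. It is drawn after the partitions have been determined. W.h.p.\ its size is $O(\pi L^2)=O(mL^{15})$.

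Fix $\chi$ as above, a threshold $\gamma\in\{1,\frac12,\dots,2^{-3L}\}$, and a power of two $p$ for which the group $G=\{i:p/2<p_i\le p\}$ is nonempty. There are $O(L)$ choices for each, and $p\ge\pi/N$. Let $k$ be the first index in $\{0,\dots,K-1\}$ with $\lambda_k\le\pi\gamma^2/(16p)$, or $k=K$ if there is none.

Every $i\in G$ has $\psi(\sigma_{k,i})\le\gamma^2/16$. For $k<K$ this follows from $\pi\psi(\sigma_{k,i})/\lambda_k\le p$, and for $k=K$ from $\lambda_K\le e^{-5L}$. So $\sigma_{k,i}\le\gamma/4$ on $G$. Also $\lambda_{k-1}\ge\pi\gamma^2/(16p)$, by the choice of $k$ or, if $k=0$, because $p\ge\pi/N$. By \eqref{eq:entropy},
\[
\log|\mathcal P_k|\le B,\qquad\text{where }B=O(L^5)\,\frac{m\chi p}{\pi\gamma^2}.
\]

For a cell of $\mathcal P_k$, let $A$ be the set of $i\in G$ such that $\ip{u_i}{x}\le-\gamma$ somewhere in the cell. For these $i$ we have $\ip{u_i}{x}\le-\gamma/2$ throughout the cell. If $B<1/2$ there is only one cell. It contains $0$, so $A$ is empty.

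Suppose instead that $B\ge1/2$. The number $Y$ of elements of $S$ that lie in $A$ is Poisson with mean at least $p|A|/2$, so $\E e^{-Y}\le e^{-p|A|/4}$. By Markov's inequality and a union bound, with probability at least $1-e^{-L}$ all cells satisfy
\[
p|A|/4\le Y+B+L\le Y+3BL .
\]
For $x$ in the cell we have $\gamma^2Y\le4\sum_{i\in S}\ip{u_i}{x}_-^2$. In both cases, then, every $x\in\mathcal K$ satisfies
\[
\gamma^2\,\big|\{i\in G:\ip{u_i}{x}\le-\gamma\}\big|\le\frac{16N}\pi\sum_{i\in S}\ip{u_i}{x}_-^2+O(L^6)\frac{m\chi}\pi .
\]
Now use $\psi(v_-)\le2^{-6L}+4\sum_\gamma\gamma^2\mathbf 1[v\le-\gamma]$, and sum over the $O(L^2)$ pairs $(p,\gamma)$. With $\pi=mL^{13}$ this gives
\[
\sum_i\psi(\ip{u_i}{x}_-)\le O(L^{-11})\frac Nm\sum_{i\in S}\ip{u_i}{x}_-^2+O(L^{-5})\chi+N2^{-6L}.
\]
Given $x$ with $e^{-L}\le F(x)\le e^L$, choose $\chi$ with $F(x)\le\chi<2F(x)$. Then \eqref{eq:sparse} follows. \qed

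\section{A Sampler for Truncated Squares}\label{app:sampler}

Here we prove Lemma~\ref{lem:sampler}. Pad $n$ to a power of two with indices that never enter $U$. Build $\Theta(L)$ independent complete binary trees, each with the indices at its leaves in uniformly random order. For each tree draw a Gaussian Johnson--Lindenstrauss matrix with $\Theta(L^3)$ rows and columns $\varphi_1,\dots,\varphi_n$. Each node stores the sum of $\varphi_iu_i^\top$ over the $i\in U$ below it. Building the trees takes $\Ot(nd)$ time. An update changes one path in each tree and takes $\Ot(d)$ time.

Consider first a set $U$ and a query $x$ that do not depend on the trees. Put $v_i=\ip{u_i}{x}$ for $i\in U$, put $v_i=0$ otherwise, and let $s=\sum_i\psi(v_i)$. The \emph{mass} of a node is the sum of $v_i^2$ over the indices below it. Multiplying the stored matrix by $x$ estimates this mass in $\Ot(d)$ time, and w.h.p.\ all these estimates have relative error at most $1/L$. If $s=0$ we see this at the root and return the empty sample. Assume that $s>0$.

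A \emph{proposal} picks a tree, a depth, and a node of that depth, each uniformly at random. It then descends to a leaf, choosing each child with probability proportional to its estimated mass. It returns nothing if the starting node has mass zero. Let $q_i$ be the probability that $i$ is proposed. Drawing a proposal takes $\Ot(d)$ time, and so does computing $q_i$ exactly for a given $i$. From a node of mass $M$ above $i$, the descent reaches $i$ with probability $\Omega(v_i^2/M)$, because the trees have depth at most $L$.

We claim that w.h.p.
\begin{equation}\label{eq:q}
q_i\ge\Omega(L^{-2})\,\psi(v_i)/s\qquad\text{for all }i .
\end{equation}
If $s<1$, then $\psi(v_i)=v_i^2$ for all $i$, the root has mass $s$, and the claim follows. Otherwise let $j$ be the least depth with $2^j\ge\min(2s,n)$, so that $2^j\le4s$. In one tree, consider the other indices below the depth $j$ ancestor of $i$. The expected sum of their values $\psi(v_{i'})$ is at most $1/2$. So this sum is less than $1$ with probability at least $1/2$, and w.h.p.\ it is less than $1$ in some tree. In that tree the ancestor has mass $M\le v_i^2+1$, whence $v_i^2/M\ge\psi(v_i)/2$ if $v_i\ne0$. A proposal starts at this node with probability $\Omega(L^{-2}/s)$. This proves \eqref{eq:q}.

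For a random proposal, the ratio $\psi(v_i)/q_i$, taken to be $0$ if nothing is returned, has mean $s$. By \eqref{eq:q} it is at most $O(L^2)s$. Averaging $\Theta(L^3)$ proposals therefore estimates $s$ within a factor of two w.h.p. From this estimate choose $\Lambda=O(L^2\nu s)$ such that $\Lambda q_i\ge\nu\psi(v_i)$ for all $i$. Draw a Poisson number of fresh proposals with mean $\Lambda$, and keep each proposed $i$ with probability $\nu\psi(v_i)/(\Lambda q_i)$. The kept indices form exactly a Poisson sample with intensities $\nu\psi(v_i)$. W.h.p.\ the time is $\Ot(d+d\nu s)$.

Finally we allow adaptive operations. Call the trees \emph{good} for a query if the mass estimates are accurate and \eqref{eq:q} holds. Run the calling algorithm with exact Poisson samples in place of our answers. Its operations are then independent of the trees, so w.h.p.\ the trees are good for all of its queries. Given the trees, couple the real run to this run one operation at a time. When the trees are good and the estimate of $s$ succeeds, our answer has the exact law, so the two answers can be made equal. A union bound over the operations shows that w.h.p.\ the two runs never separate. \qed

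\end{document}
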